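\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Hyp{\mathbb{H}}
\newcommand\cale{\mathcal{E}}
\newcommand\calg{\mathcal{G}}
\newcommand\calo{\mathcal{O}}
\newcommand\cals{\mathcal{S}}
\newcommand\tors{\mathrm{tors}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ind}{Ind}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{intro}{Theorem}
\newtheorem{introcor}[intro]{Corollary}
\newtheorem{introquestion}[intro]{Question}

\title{On the homology torsion growth of a closed hyperbolic $3$-manifold:\\ a counterexample to L\"uck's conjecture}
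\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a closed hyperbolic $3$-manifold $M$ with the following property. For every $\varepsilon>0$, there is a decreasing sequence of finite-index normal subgroups of $\pi_1(M)$, with trivial intersection, along which the logarithm of the order of the torsion in first homology is at most $\varepsilon$ times the index. This disproves L\"uck's conjecture on homology torsion growth, which predicts the rate $\vol(M)/6\pi$ for every such sequence. The proof plays the traces of two reflections against expansion in finite orthogonal groups, to show that certain Alexander polynomials have very small degree.
\end{abstract}

{\small\textbf{\textit{MSC---}} 57K32, 57M10, 57Q10, 20F55, 20E26}

\section{Introduction}

The homology of a finite cover is hard to predict, but it is expected to become regular once it is normalized by the degree and the cover is deep enough. Call \emph{residual chain} of a group a decreasing sequence of finite-index normal subgroups with trivial intersection. For Betti numbers, the expectation is L\"uck's approximation theorem \cite{Luc94}: the normalized limit is the same for all residual chains, and it is an $\ell^2$-Betti number. For the torsion part of the homology, the same role is supposed to be played by the $\ell^2$-torsion.

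Much of the evidence consists of vanishing theorems. Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} proved that the torsion grows subexponentially, in a range of degrees, for $\mathrm{SL}_d(\Z)$ and for mapping class groups. Their method was applied to $\mathrm{Out}(W_n)$ by Gaboriau, Guerch and Horbez \cite{GGH}, and to polynomially growing mapping tori in \cite{AGHK}. In all these results, the limit does not depend on the chain.

The basic case where the $\ell^2$-torsion does not vanish is that of a closed hyperbolic $3$-manifold $M$. There, L\"uck's conjecture \cite[Conjecture~1.12]{Luc13} asserts that every residual chain $(\Gamma_k)$ of $\pi_1(M)$ satisfies
\[\lim_{k\to\infty}\frac{\log|H_1(\Gamma_k,\Z)_{\tors}|}{[\pi_1(M):\Gamma_k]}=\frac{\vol(M)}{6\pi}.\]
L\^e \cite{Le18} proved that the upper limit is at most $\vol(M)/6\pi$. We show that the conjecture is false.

\begin{intro}\label{intro:main}
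There is a closed orientable hyperbolic $3$-manifold $M$ such that, for every $\varepsilon>0$, the group $\pi_1(M)$ has a residual chain $(\Gamma_k)_{k\in\mathbb N}$ with
\[\frac{\log|H_1(\Gamma_k,\Z)_{\tors}|}{[\pi_1(M):\Gamma_k]}\le\varepsilon\qquad\text{for all }k.\]
\end{intro}

The manifold $M$ is tiled by copies of a Coxeter hexagonal prism. By taking products with surfaces, one also refutes the form of the conjecture which only concerns the alternating sum over all degrees.

\begin{introcor}\label{intro:cor}
In every odd dimension at least $3$, there are a closed aspherical locally symmetric manifold $Y$ and a residual chain $(\Gamma_k)$ of $\pi_1(Y)$ such that
\[\frac{1}{[\pi_1(Y):\Gamma_k]}\sum_j(-1)^j\log|H_j(\Gamma_k,\Z)_{\tors}|\]
does not converge to the $\ell^2$-torsion of the universal cover of $Y$.
\end{introcor}

Several earlier results point in this direction. Brock and Dunfield \cite{BD} built hyperbolic integral homology spheres which converge to $\Hyp^3$ in the sense of Benjamini and Schramm, but these do not form a tower over a fixed manifold. Guo \cite{Guo} recently built cofinal towers of link complements, hence without homology torsion, over certain cusped manifolds. Avramidi, Okun and Schreve \cite{AOS} showed that in high dimensions, the degreewise form of L\"uck's conjecture is incompatible with the Singer conjecture. Kammeyer \cite{Kam} disproved the related determinant approximation conjecture, using the Heisenberg group. The idea that rational homology classes of great complexity can take the place of torsion is discussed in \cite{BD,BSV}.

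Theorem~\ref{intro:main} does not bear on the conjecture of Bergeron and Venkatesh \cite{BV}, which concerns congruence towers of arithmetic manifolds. Nor does it bear on \cite[Conjecture~1]{Le18}, which asks that the rate $\vol(M)/6\pi$ be attained by some sequence. It leaves the following questions open.

\begin{introquestion}
Does the conclusion of Theorem~\ref{intro:main} hold for every closed hyperbolic $3$-manifold? Can the chain be chosen to enter every finite-index subgroup?
\end{introquestion}

Here is an outline of the proof. The manifold $M$ is the orientation double cover of an orbifold $\calo$ with mirrors, which comes with a map to the circle. Consider the cohomology of the level surfaces, with coefficients in a representation $\tau$ of $\pi_1(\calo)$ twisted by a generic character. It is transported around the circle by linear isomorphisms, except at two levels. At each of these, one only gets a linear relation, whose dimension differs from that of the graph of an isomorphism by a multiple of the trace of a reflection in $\tau$. We let $\tau$ range over the irreducible representations of an orthogonal group in dimension $11$ over $\Z/p^{2h}\Z$. For most of them, exactly one of the two traces is nonzero. The transport equations are then slightly overdetermined or slightly underdetermined.

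The Alexander polynomial only sees the direct summands of this system that are exactly determined. Our main task is to show that, after passing to a further cover, such summands are small. This follows from expansion in the orthogonal groups, and gives the statement below. In it, $\psi\in H^1(M,\Z)$ is the class of the map to the circle, $\varphi$ is an auxiliary class, and $\Delta_X(t,z)$ is the order of the torsion submodule of the Alexander module of a cover $X$ with respect to $(\psi,\varphi)$.

\begin{intro}\label{intro:degree}
For every $\delta>0$, there is a residual chain of $\pi_1(M)$ all of whose covers $X$ satisfy $\deg_t\Delta_X\le\delta\deg X$.
\end{intro}

A polynomial of small degree may still have large coefficients. This is ruled out by the shape of the critical set of the map to the circle, which is a union of closed geodesics. Hence $\Delta_X$ has small Mahler measure, and suitable abelian covers of $X$ have little torsion.

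The use of orientation-reversing involutions to force homology is classical, see for instance \cite{Roh}. What matters here is that the homology they create, although of negligible rank, removes almost all of the torsion.

\section{Preliminaries}

\subsection{Torsion in abelian covers}

For a nonzero Laurent polynomial $f(t,z)$, let $\mathfrak m(f)$ be the mean of $\log|f|$ on the torus $|t|=|z|=1$. It is nonnegative when $f$ has integer coefficients.

Let $C_*$ be a finite complex of finitely generated free $\Z[t^{\pm1},z^{\pm1}]$-modules, and let $r$ be the rank of $\partial_2$. The order $\Delta$ of the torsion submodule of $H_1(C_*)$ is the greatest common divisor of the $r\times r$ minors of $\partial_2$.

\begin{theo}[{L\^e \cite{Le14}, see also \cite[Section~1.6]{Le18}}]\label{theo:le}
One has
\[\limsup_{q\to\infty}\frac1{q^2}\log\left|H_1\big(C_*\otimes\Z[(\Z/q\Z)^2]\big)_{\tors}\right|\le\mathfrak m(\Delta).\]
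\end{theo}

\subsection{Expansion}

For subspaces $U,U'$ of a finite-dimensional vector space, let $\dist(U,U')=\dim(U+U')-\dim(U\cap U')$. This is a distance, and it bounds $|\dim U-\dim U'|$.

\begin{theo}[{Salehi Golsefidy \cite{SG}}]\label{theo:sg}
Let $G\subseteq\mathrm{GL}_d(\Z)$ be generated by a finite symmetric set $\Sigma$, and assume that the identity component of its Zariski closure is perfect. Then the Cayley graphs, with respect to $\Sigma$, of the reductions of $G$ modulo all prime powers form a family of expanders.
\end{theo}

We use this through an observation of Lubotzky and Zelmanov \cite{LZ}.

\begin{lemma}\label{lemma:lz}
For $G$ and $\Sigma$ as above, there is a constant $C$ with the following property. If $\tau$ is an irreducible complex representation of the reduction of $G$ modulo a prime power, then every subspace $U\subseteq\tau$ satisfies
\[\min(\dim U,\operatorname{codim}U)\le C\sum_{g\in\Sigma}\dist(U,gU).\]
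\end{lemma}

\begin{proof}
Make $\tau$ unitary, and let $\pi$ be the orthogonal projection onto $U$. The action by conjugation on traceless endomorphisms has no nonzero fixed vector. So Theorem~\ref{theo:sg} gives $c>0$, depending only on $\Sigma$, such that in the Hilbert--Schmidt norm
\[\sum_{g\in\Sigma}\|g\pi g^{-1}-\pi\|^2\ge c\dim U\left(1-\frac{\dim U}{\dim\tau}\right).\]
On the other hand $\|g\pi g^{-1}-\pi\|^2=2\dim U-2\tr(g\pi g^{-1}\pi)\le\dist(U,gU)$.
\end{proof}

\subsection{Linear relations and sheaves on graphs}

Vector spaces in this subsection are complex and finite-dimensional. A \emph{relation} on $V$ is a subspace $R\subseteq V\oplus V$. Let $p_-,p_+:R\to V$ be the two projections. We denote by $\td(R)$ the dimension of the torsion submodule of the cokernel of
\[p_--tp_+:R[t]\to V[t]\]
over $\C[t]$. It is additive under direct sums, and at most $\dim V$. Let $R^{(\ell)}$ be the space of sequences $(v_0,\dots,v_\ell)$ with $(v_{j-1},v_j)\in R$ for all $j$. Let $R^\perp$ be the relation on $V^*$ formed by the pairs $(\xi,\xi')$ such that $\xi(v)=\xi'(v')$ for all $(v,v')\in R$.

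\begin{lemma}\label{lemma:kronecker}
For every $\ell\ge1$, one has $\td(R)\le\dim R^{(\ell)}$ and $\td(R)\le\dim(R^\perp)^{(\ell)}$.
\end{lemma}

\begin{proof}
Put the pencil $p_--tp_+$ in Kronecker normal form \cite[Chapter~XII]{Gan}, and gather the blocks of the finite elementary divisors. This gives compatible splittings $V=V'\oplus V''$ and $R=R'\oplus R''$ with $\dim R'=\dim V'=\td(R)$. The space $R'^{(\ell)}$ is cut out of $(R')^\ell$ by $(\ell-1)\dim V'$ equations, so its dimension is at least $\dim V'$. The relation $R^\perp$ has the summand $R'^\perp$, to which the same count applies.
\end{proof}

A \emph{sheaf} $\cals$ on a finite graph without loops consists of vector spaces $\cals_v$ and $\cals_e$ attached to the vertices and edges, and of a linear map $x\mapsto x|_e$ from $\cals_v$ to $\cals_e$ whenever $v\in e$. A \emph{section} is a family $(x_v)$ whose two restrictions to each edge agree. The \emph{excess} of a family $b$ of subspaces $b_e\subseteq\cals_e$ is
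\[\exc(b)=\sum_v\dim c_v-\sum_e\dim b_e,\qquad\text{where }c_v=\{x\in\cals_v: x|_e\in b_e\text{ for all }e\ni v\}.\]
This notion comes from the work of Friedman \cite{Fri}. The next proof is a form of Linnell's argument for the Atiyah conjecture over free groups \cite{Lin}.

\begin{lemma}\label{lemma:sheaf}
Let $\cals$ be a sheaf on a finite graph. There is a family $b$ with $\exc(b)\ge0$ and the following property. If $\cals_i$ are the pullbacks of $\cals$ to covers of degrees $d_i$ whose girths tend to infinity, then
\[\limsup_{i\to\infty}\frac{\dim\{\text{sections of }\cals_i\}}{d_i}\le\exc(b).\]
\end{lemma}

\begin{proof}
We may assume that the graph is connected. Choose orientations and inner products, so that sections form the kernel of a coboundary operator $\partial$. The normalized spectral measures of $\partial^*\partial$ on the covers converge weakly to the spectral measure on the universal cover. So the upper limit is at most the von Neumann dimension of the space $\mathcal H$ of $\ell^2$ sections over this tree.

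Let $b_e$ be the space of values taken by elements of $\mathcal H$ on a lift of $e$. Then $\mathcal H$ is the kernel of $\partial:\ell^2(c)\to\ell^2(b)$, and it suffices to show that this map has dense image. Let $y\in\ell^2(b)$ be orthogonal to the image, and let $x\in\mathcal H$. Then $e\mapsto\langle x|_e,y_e\rangle$ is a summable flow on the tree, with zero divergence at each vertex. Summing the divergence over a half-tree shows that the flow vanishes. Thus $y_e$ is orthogonal to $b_e$ for every $e$, and $y=0$.
\end{proof}

\section{The manifold and its orthogonal quotients}

\subsection{A tube made of bricks}

Consider the product of a hexagon with $[0,1]$, and index its lateral faces by $\Z/6\Z$. Give consecutive lateral faces the dihedral angle $\pi/2$. Let the bottom face make the angle $\pi/2$ with the even faces and $\pi/4$ with the odd ones, and make the opposite choice for the top face. The angles at each vertex add up to $5\pi/4$. There is no prismatic $3$-circuit, and the angles along each prismatic $4$-circuit add up to $3\pi/2$. By Andreev's theorem \cite{And}, this prism is a compact Coxeter polyhedron in $\Hyp^3$.

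Reflecting it repeatedly in its top and bottom faces produces an infinite right-angled polyhedron, which we identify with the product of the hexagon with $\R$. We call the second coordinate the \emph{height}. The faces of this tube are the \emph{bricks}
\[F_{i,k}=(\text{side }i)\times[k-1,k+1],\qquad i\in\Z/6\Z,\quad k\in\Z,\quad i\equiv k\bmod 2.\]
The brick $F_{i,k}$ is adjacent to the six bricks $F_{i,k\pm2}$ and $F_{i\pm1,k\pm1}$. The reflections $r_F$ in the bricks generate a right-angled Coxeter group $W_\infty$. The three bricks with second index $k$ form the \emph{row} $k$. Let
\[P_k=\langle r_F:F\text{ in row }k\rangle,\qquad H_k=\langle P_k,P_{k+1}\rangle,\qquad N_k=\langle P_{k-1},P_k,P_{k+1}\rangle.\]
Thus $P_k$ is a free product of three groups of order $2$. The group $H_k$ is that of the hexagonal orbifold at height $k+\frac12$, and $N_k$ is that of the aspherical orbifold between the heights $k\pm\frac12$, which we call a \emph{slab}.

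Let $u$ be the product of the reflections in the planes of heights $0$ and $2$, ordered so that it raises the height by $4$. Fix an integer $m\ge50$; a further lower bound will be imposed after Lemma~\ref{lemma:rigidity}. The group
\[\Lambda=W_\infty\rtimes\langle u^m\rangle\]
is a cocompact lattice in the isometry group of $\Hyp^3$. Let $\psi:\Lambda\to\Z$ be the projection with $\psi(u^m)=1$.

The bricks $F_{0,0}$ and $F_{1,2m+1}$ and their translates under $\langle u^m\rangle$ are called \emph{special}, as are the rows that contain them. Other bricks and rows are \emph{ordinary}. Let $A\cong(\Z/2\Z)^{12}$ have as a basis the set of \emph{colors} $(i,k\bmod4)$ with $i\equiv k\bmod 2$. Define $\lambda:\Lambda\to A$ by sending the reflection in an ordinary brick to its color, and by sending $u^m$ and the reflections in special bricks to $0$. Let
\[\Gamma=\ker\lambda,\qquad\calo=\Gamma\backslash\Hyp^3.\]
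Every finite subgroup of $\Lambda$ is conjugate into a group generated by pairwise adjacent bricks. Such bricks have distinct colors, and at most one of them is special. So the only nontrivial torsion elements of $\Gamma$ are reflections. The orientation double cover $M$ of $\calo$ is therefore a closed hyperbolic manifold. It is the manifold of Theorem~\ref{intro:main}.

\begin{lemma}\label{lemma:phi}
There is a homomorphism $\varphi:\Gamma\to\Z$ which is nonzero on all $\Lambda$-conjugates of $(r_Fr_{F'})^2$, whenever $F,F'$ are distinct ordinary bricks of the same row.
\end{lemma}

\begin{proof}
Map $\Lambda$ to $\Z/2\Z\ast\Z/2\Z$ by sending the ordinary bricks of the color of $F$ to the first generator, those of the color of $F'$ to the second, and all other generators to the identity. This respects the relations, because bricks of these two colors are never adjacent. The group $\Gamma$ is mapped into the commutator subgroup, which is infinite cyclic, and each conjugate of $(r_Fr_{F'})^2$ is mapped to a generator. Only finitely many classes of $H_1(\Gamma,\Z)$ are involved, so a generic integral combination of these homomorphisms works.
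\end{proof}

We fix such a $\varphi$. Finally, $\Lambda$ is the fundamental group of a cycle of groups of length $4m$, with vertex groups $N_k$ and edge groups $H_k$. Let $\calg$ be the quotient of its Bass--Serre tree by $\Gamma$. Above $k\in\Z/4m\Z$, the vertices of $\calg$ are the cosets of $\lambda(N_k)$ in $A$, and its edges are the cosets of $\lambda(H_k)$. The group $\Gamma$ maps onto the free group $\Phi=\pi_1(\calg)$, with all vertex stabilizers in the kernel. We fix a residual chain $(\Phi_i)$ of $\Phi$.

\subsection{An integral representation}

The part of the tube between heights $0$ and $2$ is a Coxeter polyhedron with $11$ faces: two horizontal ones, and nine that come from the rows $0,1,2$. Its reflection group $W$ contains $\Lambda$. Define a symmetric form $B$ on $\Z^{11}$, with one basis vector for each face, as follows. The diagonal entry is $4$ for the three bricks of row $1$, and $2$ for the other faces. The entry of two distinct faces is $0$ if their angle is $\pi/2$, it is $-2$ if their angle is $\pi/4$, and it is $-L$ if they are disjoint.

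The determinant of $B$ is a polynomial in $L$, whose value at $0$ is $-2^{15}$. We fix an even integer $L\ge4$ for which it does not vanish. Sending each generator to the reflection in the corresponding basis vector defines a representation $W\to\mathrm O(B,\Z)$, which is faithful by the theorem of Tits and Vinberg \cite{Vin}. Its determinant is the orientation character. Each brick acts as the reflection in a vector $e_F$, with $B(e_F,e_F)=2$ in even rows and $B(e_F,e_F)=4$ in odd rows.

Let $G$ be the kernel of the homomorphism $\langle P_{-1},\dots,P_3\rangle\to A$ that sends \emph{every} brick to its color. This finitely generated group does not depend on $m$.

\begin{lemma}\label{lemma:zariski}
The group $G$ is Zariski dense in $\mathrm{SO}(B)$.
\end{lemma}

\begin{proof}
The argument is of the same kind as in \cite{BH}. Identify $\mathfrak{so}(B)$ with $\bigwedge^2\C^{11}$, and let $\mathfrak g$ be the Lie algebra of the Zariski closure of $\langle P_{-1},\dots,P_3\rangle$. If two bricks $F,F'$ in these rows are disjoint, then $r_Fr_{F'}$ has infinite order and fixes the orthogonal of $\{e_F,e_{F'}\}$ pointwise. Hence $e_F\wedge e_{F'}\in\mathfrak g$. Modulo $x\wedge y$ and $y\wedge w$, the bracket $[x\wedge y,y\wedge w]$ equals $\pm B(y,y)\,x\wedge w$. The disjointness graph of these fifteen bricks is connected, so $\mathfrak g$ contains $e_F\wedge e_{F'}$ for all pairs.

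The rows $-1$ and $3$ are the mirror images of row $1$ in the two horizontal faces, which are not orthogonal to it. So the vectors $e_F$ span $\C^{11}$, and $\mathfrak g=\mathfrak{so}(B)$.
\end{proof}

Let $p\equiv3\bmod8$ be a prime that does not divide $\det B$, and let $h\ge1$. Set
\[Q=Q_{p,h}=\mathrm O(B,\Z/p^{2h}\Z).\]
Let $\Omega\subseteq Q$ be the common kernel of the determinant and the spinor norm, a subgroup of index $4$. By Lemma~\ref{lemma:zariski} and strong approximation \cite{MVW}, if $p$ is large enough then the image of $G$ in $Q$ contains $\Omega$ for every $h$. We only consider such primes.

\subsection{Traces of reflections}

Let $s_0,s_1$ be the reflections in $F_{0,0}$ and $F_{1,2m+1}$. An irreducible complex representation $\tau$ of $Q$ is \emph{unbalanced} if it stays irreducible on $\Omega$, and exactly one of the integers $\tr\tau(s_0)$ and $\tr\tau(s_1)$ is nonzero. Recall that the Plancherel measure gives $\tau$ the mass $(\dim\tau)^2/|Q|$.

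\begin{prop}\label{prop:unbalanced}
The unbalanced representations have Plancherel measure at least $1-110/p$.
\end{prop}

\begin{proof}
We use the standard description of regular representations of even level, as in \cite{Ger}. The kernel $K$ of reduction modulo $p^h$ is abelian and isomorphic to $\mathfrak{so}(B,\Z/p^h\Z)$. Through the trace form, its characters are indexed by the elements $f$ of this Lie algebra. An irreducible representation splits under $K$ as $\tau=\bigoplus_f\tau_f$, where $f$ ranges over one $Q$-orbit, and $\tau_f$ is irreducible under the stabilizer $Q_f$. The Plancherel measure induces the uniform measure on the set of all $f$. The discriminant of the characteristic polynomial is a nonzero polynomial of degree $110$ modulo $p$. It therefore suffices to show that $\tau$ is unbalanced when $f$ has distinct eigenvalues modulo $p$.

Lift $f$ to $\tilde f\in\mathfrak{so}(B,\Z/p^{2h}\Z)$, and let $Z$ be the centralizer of $\tilde f$ in $Q$. The matrices that commute with $f$ or $\tilde f$ are the polynomials in it, so $Z$ is abelian. It maps onto the orthogonal centralizer of $f$: lift an element to a polynomial $x$ in $\tilde f$, and replace $x$ by $x(x^*x)^{-1/2}$, where $x^*$ is the adjoint. Hence $Q_f=ZK$. As $K$ acts on $\tau_f$ by scalars, $\tau_f$ is a line.

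Since $\tilde f$ is skew and $11$ is odd, zero is a simple eigenvalue of $\tilde f$. Its kernel is an orthogonal direct summand, spanned by a vector $v$ of unit norm, and the reflection $r_v$ lies in $Z$. Suppose that the reflection $r_w$ in a vector of unit norm lies in $Q_f$. Then $fw$ is a multiple of $w$ modulo $p^h$, and it is orthogonal to $w$, so it vanishes. Thus $r_w\in r_vK$. As $K$ has odd order, $r_w$ and $r_v$ act on $\tau_f$ by the same sign. By conjugation, this sign $\epsilon$ is the same for all $f$ in the orbit. Therefore
\[\tr\tau(r_w)=\epsilon\cdot\#\{f\text{ in the orbit}:r_w\in Q_f\}.\]
By Witt's theorem, this is nonzero exactly when $B(w,w)/B(v,v)$ is a square. Since $2$ is not a square modulo $p$, this happens for exactly one of $s_0,s_1$.

Finally, $Z$ contains $-1$, and its reduction modulo $p$ contains the rational points of a maximal torus of $\mathrm{SO}(B)$. The spinor norm is nontrivial on these, by Lang's theorem applied to the preimage of the torus in the spin group. So $\Omega Z=Q$. The group $\Omega$ contains $K$ and permutes transitively the lines $\tau_f$, on which $K$ acts by distinct characters. Hence it acts irreducibly.
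\end{proof}

\section{Transport of cohomology around the circle}

The height induces a map $\calo\to\R/4m\Z$. Let $S_\calo$ be the preimage of $m+\frac12$, and let $N_\calo$ be obtained by cutting $\calo$ along $S_\calo$. Given a finite-dimensional complex representation $\cale$ of $\Gamma$, let
\[R(\cale)\subseteq H^1(S_\calo,\cale)\oplus H^1(S_\calo,\cale)\]
be the image of $H^1(N_\calo,\cale)$ under restriction to the two ends. Here cohomology is orbifold cohomology. By Poincar\'e--Lefschetz duality,
\begin{equation}\label{eq:duality}
R(\cale)^\perp=R(\cale^*\otimes\det).
\end{equation}

Fix a transcendental number $\zeta\in\C$, and write $\zeta^\varphi$ for the corresponding character of $\Gamma$. Let $\gamma_1,\dots,\gamma_4$ be the elements $(s_jr_F)^2$, where $j\in\{0,1\}$ and $F$ is an ordinary brick in the row of $s_j$. They have infinite order. For an irreducible representation $\tau$ of $Q$, let
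\[n=n_\tau=2^{11}\dim\tau,\qquad\beta_\tau=2^{12}\sum_{j=1}^4\dim\tau^{\gamma_j},\]
where $\tau^{\gamma}$ is the fixed space of $\gamma$. This section is devoted to the following theorem.

\begin{theo}\label{theo:transport}
If $m$ is large enough, then for all $p$ and $h$ as above and every unbalanced representation $\tau$ of $Q_{p,h}$, one has
\[\limsup_{i\to\infty}\frac{\td R(\tau\otimes\zeta^\varphi\otimes\C[\Phi/\Phi_i])}{[\Phi:\Phi_i]}\le10\sqrt{n_\tau\beta_\tau}.\]
\end{theo}

By Lemmas~\ref{lemma:kronecker} and~\ref{lemma:sheaf}, we have to bound the excess of a family of subspaces along a long cylinder. We first compute what each slab contributes (Lemmas~\ref{lemma:ordinary} and~\ref{lemma:special}). We then show that a family which loses little excess over several ordinary rows is almost zero or almost everything (Lemma~\ref{lemma:rigidity}). In the second case it loses excess at every turn around the circle, because of the trace, and this cannot go on for long (Lemma~\ref{lemma:excess}).

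We work with the $\Lambda$-module
\[E=\Ind_\Gamma^\Lambda(\tau\otimes\zeta^\varphi)=\tau\otimes\Ind_\Gamma^\Lambda\zeta^\varphi=\bigoplus_{a\in A}E_a,\]
of dimension $2n$, in which $g$ maps $E_a$ to $E_{a+\lambda(g)}$. A cocycle on a group generated by bricks is a family of vectors $v_F\in\ker(1+r_F)$ such that
\[(1-r_{F'})v_F=(1-r_F)v_{F'}\qquad\text{for adjacent }F,F'.\]
The coboundaries are the families $v_F=(1-r_F)x$.

If $F,F'$ are distinct ordinary bricks of the same row, then $(r_Fr_{F'})^2$ acts on each $E_a$ as a nontrivial power of $\zeta$ times an operator of finite order. So $1$ is not an eigenvalue, and the dihedral group $\langle r_F,r_{F'}\rangle$ has no cohomology with coefficients in $E$. In particular:
\begin{equation}\label{eq:primitive}
\text{every cocycle on }\langle r_F,r_{F'}\rangle\text{ is the coboundary of a unique vector of }E.
\end{equation}

Let $V_k=H^1(H_k,E)$. It is a direct sum indexed by the cosets of $\lambda(H_k)$ in $A$. We call a subspace \emph{graded} if it is the sum of its intersections with these summands. Let $R_k\subseteq V_{k-1}\oplus V_k$ be the image of $H^1(N_k,E)$.

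Each of the groups $H_{k-1},H_k,N_k$ is obtained from $P_k$ by amalgamating three groups $D\times T$ along $D$. Here $D$ ranges over the dihedral groups generated by two bricks of row $k$, and $T$ has order $2$ for the hexagons and $4$ for the slab.

\begin{lemma}\label{lemma:ordinary}
If row $k$ is ordinary, then restriction identifies the cohomology of each of $H_{k-1},H_k,N_k$ with $H^*(P_k,E)$. The latter is concentrated in degree $1$, and has dimension $n$.
\end{lemma}

\begin{proof}
The groups $D$ and $D\times T$ have no cohomology, so the first assertion follows from the Mayer--Vietoris sequence. The group $P_k$ is virtually free and has no nonzero fixed vector. By~\eqref{eq:primitive}, the space $H^1(P_k,E)$ is isomorphic to $\ker(1+r_F)$ for any brick $F$ of the row, and $r_F$ has trace zero.
\end{proof}

Every hexagon contains an ordinary row. So its cohomology is reduced to $V_k$, which has dimension $n$. Across an ordinary row, $R_k$ is the graph of an isomorphism, and we use it to identify $V_{k-1}$ with $V_k$. This identification does not respect the gradings.

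\begin{lemma}\label{lemma:special}
Suppose that row $k$ contains a special brick, with reflection $s$. Then $H^1(N_k,E)$ maps isomorphically onto $R_k$. Moreover, let $b\subseteq V_{k-1}$ and $b'\subseteq V_k$ be graded subspaces of dimensions $x$ and $x'$, and let $\kappa=\dim(R_k\cap(b\oplus b'))-\frac12(x+x')$. Then
\begin{align}
\kappa&\le\beta_\tau-\tfrac12|x-x'|,\label{eq:k1}\\
\kappa&\le\tfrac14(x+x'),\label{eq:k2}\\
\kappa&\le\tfrac14\big((n-x)+(n-x')\big)+2^{10}\tr\tau(s).\label{eq:k3}
\end{align}
\end{lemma}

\begin{proof}
By~\eqref{eq:primitive}, a class on $H_{k-1}$, $H_k$ or $N_k$ has a unique representative that vanishes on the two ordinary bricks of row $k$. The first assertion follows.

It also holds for $E^*\otimes\det$, which is a module of the same form. By duality in the slab, $H^2(N_k,E)=0$, so the cohomology of $N_k$ is concentrated in degree $1$. As $\varphi$ vanishes on the conjugates of $s$, the trace of $s$ on $E$ is $\theta=2^{12}\tr\tau(s)$. Every other nontrivial product of pairwise adjacent bricks of $N_k$ has nonzero image under $\lambda$, hence trace zero. The Euler characteristics with coefficients in $E$ are therefore
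\[\chi(P_k)=-n+\theta/2,\qquad\chi(D)=\theta/2,\qquad\chi(D\times T)=\theta/8\]
for the two groups $D$ that contain $s$. The third group contributes nothing. Thus $\chi(N_k)=-n-\theta/4$, that is,
\[\dim R_k=n+2^{10}\tr\tau(s).\]

Let $I=R_k\cap(0\oplus V_k)$. Its elements are the cocycles that vanish on the rows $k-1$ and $k$. For such a cocycle and a brick $F$ of row $k+1$, the vector $v_F$ is fixed by the three neighbors of $F$ in the rows $k-1$ and $k$. This has two consequences.

First, $v_F$ is fixed by one of the groups $D$. If $s\notin D$, then $v_F=0$. Otherwise $v_F$ is fixed by a conjugate of some $\gamma_j$. This element is a product of two reflections of $\Gamma$, so it acts trivially on $\Ind_\Gamma^\Lambda\zeta^\varphi$. Hence $\dim I\le\beta_\tau$.

Second, split $E=E^0\oplus E^1$ according to the parity of the number of colors of row $k-1$ that occur in $a\in A$. The group $H_k$ preserves this splitting, so $V_k=V^0\oplus V^1$, and $b'$ splits accordingly. Each brick of row $k-1$ exchanges $E^0$ and $E^1$, so $v_F$ is determined by either of its two components. Thus $I$ projects injectively to both $V^0$ and $V^1$, and $\dim(I\cap b')\le x'/2$.

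It follows that $\dim(R_k\cap(b\oplus b'))\le x+\min(\beta_\tau,x'/2)$. The same bound holds with $x$ and $x'$ exchanged, which gives \eqref{eq:k1} and~\eqref{eq:k2}. Finally, $R_k^\perp$ is the relation attached to $E^*\otimes\det$, the annihilators $b^\perp,b'^\perp$ are graded, and
\[\dim(R_k\cap(b\oplus b'))=\dim R_k-(2n-x-x')+\dim\big(R_k^\perp\cap(b^\perp\oplus b'^\perp)\big).\]
Applying \eqref{eq:k2} to the last term gives~\eqref{eq:k3}.
\end{proof}

Expansion enters through the next lemma. It is essential that the bound be linear in $d$, with no error term, because $\tr\tau(s)$ may be tiny compared with $n$.

\begin{lemma}\label{lemma:rigidity}
There is a constant $C_0$, independent of $m,\varphi,\zeta,p,h$, with the following property. Let $\tau$ be unbalanced, and assume that the rows $4j-2,\dots,4j+4$ are ordinary. Let $b_k\subseteq V_k$ be graded subspaces for $4j-2\le k\le4j+3$, and let $d=\sum_{k=4j-1}^{4j+3}\dist(b_{k-1},b_k)$. Then
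\[\min(\dim b_{4j},\,n-\dim b_{4j})\le C_0d.\]
\end{lemma}

\begin{proof}
We only use the five rows $4j-1,\dots,4j+3$. Identify the spaces $V_k$ and $H^1(P_k,E)$ with a single space $V$, and let $b=b_{4j}$. Write $U\lesssim U'$ if $\dim((U+U')/U')$ is at most $d$ times an absolute constant, and $U\approx U'$ if this holds in both directions. These relations are transitive, and they are preserved by sums, images and preimages. We will use these properties a bounded number of times.

For a coset $Y$ of $\lambda(P_k)$, let $\pi_Y$ be the corresponding projection of $V=H^1(P_k,E)$. Since $\lambda(P_k)=\lambda(H_{k-1})\cap\lambda(H_k)$, it is the product of a projection that preserves $b_{k-1}$ and one that preserves $b_k$. Therefore
\begin{equation}\label{eq:pages}
\pi_Yb\lesssim b.
\end{equation}
For a brick $F$ and $x\in E_a$, let $\iota_{F,a}(x)\in V$ be the class of the cocycle on the row of $F$ which equals $(1-r_F)x$ on $F$ and vanishes on the two other bricks. By~\eqref{eq:primitive}, the maps $\iota_{F,a}$ are injective, and for fixed $F$ their images span $V$. Let
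\[U_{F,a}=\iota_{F,a}^{-1}(b)\subseteq E_a.\]
From the definition, $U_{F,a+\lambda(r_F)}=r_FU_{F,a}$.

\medskip\noindent\emph{Step 1: changing rows.} Number the bricks of two consecutive rows cyclically from $1$ to $6$. Denote their reflections by $r_i$ and their colors, which are linearly independent, by $\lambda_i$. A cocycle $(v_1,v_3,v_5)$ on the first row extends to the hexagon by
\begin{equation}\label{eq:extend}
v_i=(1-r_i)y^{(i)}\quad(i\text{ even}),\qquad\text{where }(1-r_{i\pm1})y^{(i)}=v_{i\pm1}.
\end{equation}
The vectors $y^{(i)}$ exist and are unique by~\eqref{eq:primitive}.

For the cocycle $((1-r_1)x,0,0)$ with $x\in E_a$, the vector $y^{(4)}$ is zero, $y^{(6)}$ is supported on $a+\langle\lambda_1,\lambda_5\rangle$, and
\[y^{(2)}=(1+r_3+r_1r_3+r_3r_1r_3)(1-g)^{-1}x,\qquad g=(r_1r_3)^2.\]
Hence the projections of $\iota_{1,a}(x)$ associated with the cosets of $\langle\lambda_2,\lambda_4,\lambda_6\rangle$ through $a+\lambda_3$ and $a+\lambda_1+\lambda_3$ are
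\begin{equation}\label{eq:two}
\iota_{2,a+\lambda_3}\big(r_3(1-g)^{-1}x\big)\qquad\text{and}\qquad\iota_{2,a+\lambda_1+\lambda_3}\big(r_1r_3(1-g)^{-1}x\big).
\end{equation}
The same formulas hold after any symmetry of the hexagon.

\medskip\noindent\emph{Step 2: the spaces $U_{F,a}$ hardly depend on $F$.} By \eqref{eq:pages} and~\eqref{eq:two},
\begin{equation}\label{eq:incl}
r_3(1-g)^{-1}U_{1,a}\lesssim U_{2,a+\lambda_3},\qquad r_1r_3(1-g)^{-1}U_{1,a}\lesssim U_{2,a+\lambda_1+\lambda_3}.
\end{equation}
So $\sum_a\dim U_{1,a}\le\sum_a\dim U_{2,a}+O(d)$, and the reverse inequality holds by symmetry. We may therefore replace $\lesssim$ by $\approx$ in~\eqref{eq:incl}. Comparing the two relations gives $r_1U_{2,a}\approx U_{2,a+\lambda_1}$ for all $a$. By symmetry $r_3U_{2,a}\approx U_{2,a+\lambda_3}$, and thus $gU_{2,a}\approx U_{2,a}$. The first relation now gives $U_{1,a}\approx(1-g)U_{2,a}\lesssim U_{2,a}$. By symmetry again, $U_{1,a}\approx U_{2,a}$.

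Any two bricks of the five rows are joined by a chain of such pairs. So there are subspaces $U_a\subseteq E_a$ with $U_{F,a}\approx U_a$ and $r_FU_a\approx U_{a+\lambda(r_F)}$ for all $F$ and $a$.

\medskip\noindent\emph{Step 3: expansion.} The group $u^jGu^{-j}$ preserves $E_0$, and acts on it through $\tau$ up to scalars. This action is irreducible, because the image of the group contains $\Omega$. By Step~2, each element of a fixed generating set moves $U_0$ by $O(d)$. Lemma~\ref{lemma:lz} gives $U_0\approx0$ or $U_0\approx E_0$. The five rows carry all twelve colors, so the same alternative holds for all $a$ simultaneously. If $U_a\approx E_a$ for all $a$, then $b\approx V$.

Assume that $U_a\approx0$ for all $a$. Let $Y$ be a coset of $\langle\lambda_1,\lambda_3,\lambda_5\rangle$ and $Y'$ a coset of $\langle\lambda_2,\lambda_4,\lambda_6\rangle$. The identity of $V$ is the sum of the operators $\pi_{Y'}\pi_Y$, so it suffices to show that $b'=\pi_{Y'}\pi_Yb$ has dimension $O(d)$. By~\eqref{eq:extend}, this space is zero unless $Y\cap Y'$ is a point $a$, in which case it lies in the sum of the images of $\iota_{2,a},\iota_{4,a},\iota_{6,a}$. These three maps add up to zero, so every element of $b'$ has the form $\iota_{2,a}(x)+\iota_{6,a}(x')$.

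Apply the projection associated with the coset of $\langle\lambda_1,\lambda_3,\lambda_5\rangle$ through $a'=a+\lambda_2+\lambda_4$. By Step~1, it kills the second term, and it sends the first to $\iota_{3,a'}(\Theta x)$ for some isomorphism $\Theta:E_a\to E_{a'}$. By~\eqref{eq:pages} and since $U_{3,a'}\approx0$, the vectors $x$ that occur span a space of dimension $O(d)$. The same holds for the vectors $x'$. Hence $b\approx0$.
\end{proof}

From now on we fix $m\ge\max(50,20C_0)$.

\begin{lemma}\label{lemma:excess}
Let $\tau$ be unbalanced, with $\tr\tau(s_0)+\tr\tau(s_1)<0$. Let $\beta>0$ satisfy $\beta_\tau\le\beta\le n/100$, and let $\ell$ be large enough in terms of $n$ and $\beta$. Let $b_k\subseteq V_k$ be graded subspaces for $m\le k\le m+4m\ell$, with $b_k=V_k$ at both ends. Then
\[e:=\sum_{m<k\le m+4m\ell}\dim\big(R_k\cap(b_{k-1}\oplus b_k)\big)-\sum_{m<k<m+4m\ell}\dim b_k\le8\sqrt{n\beta}.\]
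\end{lemma}

\begin{proof}
We may assume that $e\ge0$. The $2\ell$ special rows separate \emph{stretches}, each of which consists of at least $m$ ordinary rows. For a stretch $I$, let $d_I=\sum_{k\in I}\dist(b_{k-1},b_k)$. With $\kappa_k$ defined as in Lemma~\ref{lemma:special}, we have
\begin{equation}\label{eq:balance}
2(n-e)=\sum_Id_I-2\sum_{k\text{ special}}\kappa_k.
\end{equation}

In each stretch, Lemma~\ref{lemma:rigidity} applies to at least $m/5$ values of $j$, and each term of $d_I$ is used at most twice. So one of the dimensions $\dim b_k$ along $I$ is within $10C_0d_I/m\le d_I/2$ of a number $\omega_I\in\{0,n\}$. Consequently, all dimensions along $I$ are within $2d_I$ of $\omega_I$, and the first and last ones, $x_I$ and $y_I$, satisfy
\begin{equation}\label{eq:ends}
|x_I-\omega_I|+|y_I-\omega_I|\le2d_I.
\end{equation}

Let $\rho=\sqrt{n\beta}$, so that $10\beta\le\rho\le n/10$. Call a stretch \emph{calm} if $d_I\le\rho$. Call a special row \emph{quiet} if it separates two calm stretches with the same value of $\omega$. Among the special rows, $\ell$ have negative trace and the others have trace zero. Let $q$ be the number of quiet rows with negative trace and $\omega=n$.

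At the quiet rows, we use \eqref{eq:k2} if $\omega=0$ and \eqref{eq:k3} if $\omega=n$. By~\eqref{eq:ends}, the calm stretches and the quiet rows together contribute at least $2q$ to the right-hand side of~\eqref{eq:balance}.

At the other special rows, \eqref{eq:k1} gives $-2\kappa_k\ge|\dim b_k-\dim b_{k-1}|-2\beta$. Such a row either borders a stretch with $d_I>\rho$, or has $|\dim b_k-\dim b_{k-1}|\ge n-4\rho\ge\rho$. Therefore
\begin{equation}\label{eq:final}
2(n-e)\ge\Big(1-\frac{4\beta}\rho\Big)Z+2q,\qquad Z=\sum_{I\text{ not calm}}d_I+\sum_{\substack{k\text{ special}\\\text{not quiet}}}|\dim b_k-\dim b_{k-1}|.
\end{equation}

In particular $q\le n$ and $Z\le4n$, so at most $4n/\rho$ stretches fail to be calm. If $\ell>n+8n/\rho$, it follows that some calm stretch has $\omega_I=0$. Truncate the sequence $(\dim b_k)$ to the interval $[2\rho,n-2\rho]$. The truncated sequence is constant along calm stretches and across quiet rows, so its total variation is at most $Z$. It starts and ends at $n-2\rho$, and it visits $2\rho$. Hence $Z\ge2(n-4\rho)$, and \eqref{eq:final} yields $e\le4\rho+4\beta n/\rho=8\rho$.
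\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:transport}]
The quotient in the statement is at most $n$, so we may assume that $\beta_\tau<n/100$. Take any $\beta\in(\beta_\tau,n/100]$, and let $R=R(\tau\otimes\zeta^\varphi\otimes\C[\Phi/\Phi_i])$.

Assume first that the nonzero trace is negative, and let $\ell$ be as in Lemma~\ref{lemma:excess}. Consider the finite subgraph of the infinite cyclic cover of $\calg$ spanned by the vertices above $m<k\le m+4m\ell$. The summands of the spaces $H^1(N_k,E)\cong R_k$ and $V_k$, with the restriction maps, form a sheaf $\cals$ on it. A family of subspaces of its edge spaces is a sequence of graded subspaces $b_k$, and its excess is the number $e$ of Lemma~\ref{lemma:excess}.

Let $\cals_i$ be the pullback of $\cals$ to the cover induced by $\Phi_i$. The girths of these covers tend to infinity. Vertex stabilizers act trivially on $\Phi/\Phi_i$, so $\cals_i$ is made of the cohomology of the slabs and level surfaces with coefficients in $\tau\otimes\zeta^\varphi\otimes\C[\Phi/\Phi_i]$. Every element of $R^{(\ell)}$ is thus obtained by restricting a section of $\cals_i$. By Lemmas~\ref{lemma:sheaf} and~\ref{lemma:excess},
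\[\limsup_{i\to\infty}\frac{\dim R^{(\ell)}}{[\Phi:\Phi_i]}\le8\sqrt{n\beta}.\]

If the nonzero trace is positive, apply this to $\tau^*\otimes\det$ and $\zeta^{-1}$. That representation is unbalanced, with the opposite traces and the same $\beta_\tau$. By~\eqref{eq:duality}, we get the same bound for $(R^\perp)^{(\ell)}$. In both cases we conclude by Lemma~\ref{lemma:kronecker}, letting $\beta$ decrease to $\beta_\tau$.
\end{proof}

\section{From degree to torsion, and proof of the main results}

Let $S\subseteq M$ be the preimage of $S_\calo$, and let $N$ be $M$ cut along $S$. The horizontal edges of the bricks lift to finitely many disjoint closed geodesics of $M$, away from which the height function is locally a projection. Transversally to each of them, it has the form $|y|-|x|$. Crossing such a geodesic therefore amounts, up to homotopy, to attaching an annulus or a M\"obius band along its boundary.

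It follows that $N$ is homotopy equivalent to a complex obtained from its lower end $S$ by attaching one $1$-cell and one $2$-cell for each of these geodesics. The incidence matrix of these cells is triangular. Up to units, its diagonal entries have the form $1\pm\gamma$, with $\gamma\in\pi_1(M)$ of infinite order.

Let $X\to M$ be a finite cover, and twist its chains by $t^\psi z^\varphi$. The resulting complex is homotopy equivalent to the mapping cone $C_*(X)$ of
\[i_--t\,i_+:C_*(S_X)\to C_*(N_X),\]
where $S_X,N_X$ are the induced covers and $i_\pm$ are the inclusions of the two ends. This cone is defined over $\Z[z^{\pm1}][t]$. Let $r$ be the rank of its differential $\partial_2$, and let $f_X$ be the greatest common divisor, in this ring, of the $r\times r$ minors of $\partial_2$. Then $f_X$ equals $\Delta_X$ up to sign and a monomial. We write $\deg_tf_X$ for its degree as a polynomial in $t$, which includes its order of vanishing at $t=0$.

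The next proposition implies Theorem~\ref{intro:degree}.

\begin{prop}\label{prop:degree}
For every $\delta>0$, there is a residual chain of $\pi_1(M)$ all of whose covers $X$ satisfy $\deg_tf_X\le\delta\deg X$.
\end{prop}

\begin{proof}
After $z$ is specialized to a transcendental number, $\deg_tf_X$ is the dimension of the torsion submodule of $H_1(C_*(X))$ over $\C[t]$. The twisted homology of $S_X$ is concentrated in degree $1$, by Lemma~\ref{lemma:ordinary} applied to the covers considered below. So this module is the cokernel of $i_--t\,i_+$ on first homology. A matrix and its transpose have the same elementary divisors, and therefore
\[\deg_tf_X=\td R\big(\C[\Gamma/\pi_1(X)]\otimes\zeta^\varphi\big).\]

Let $X=X_{h,i}$ correspond to the kernel of $\Gamma\to Q_{p,h}\times\Phi/\Phi_i$. This kernel preserves the orientation, so $X$ is a regular cover of $M$. As a $\Gamma$-module, $\C[Q]\otimes\C[\Phi/\Phi_i]$ is a multiple of $\C[\Gamma/\pi_1(X)]$. Hence
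\[\frac{\deg_tf_X}{2\deg X}=\sum_\tau\frac{\dim\tau}{|Q|}\cdot\frac{\td R(\tau\otimes\zeta^\varphi\otimes\C[\Phi/\Phi_i])}{[\Phi:\Phi_i]}.\]
By Proposition~\ref{prop:unbalanced}, the representations that are not unbalanced contribute at most $110\cdot2^{11}/p$. By Theorem~\ref{theo:transport} and the Cauchy--Schwarz inequality, the upper limit as $i\to\infty$ of the remaining sum is at most
\[10\Big(\sum_\tau\frac{n_\tau\dim\tau}{|Q|}\Big)^{1/2}\Big(\sum_\tau\frac{\beta_\tau\dim\tau}{|Q|}\Big)^{1/2}=10\Big(2^{23}\sum_{j=1}^4\frac1{o_h(\gamma_j)}\Big)^{1/2},\]
where $o_h(\gamma_j)$ is the order of $\gamma_j$ in $Q_{p,h}$. These orders tend to infinity with $h$.

Fix $p$ large in terms of $\delta$. For all large $h$, the cover $X_{h,i}$ then satisfies the required inequality as soon as $i$ is at least some $i(h)$, which we take increasing. The covers $X_{h,i(h)}$ form a tower. Their groups have trivial intersection, because $W$ embeds in $\mathrm O(B,\Z)$.
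\end{proof}

\begin{prop}\label{prop:mahler}
For every $\varepsilon>0$, there are $\delta>0$ and a finite set $\mathcal F\subseteq\pi_1(M)\setminus\{1\}$ with the following property. If $X\to M$ is a finite regular cover with $\pi_1(X)\cap\mathcal F=\emptyset$ and $\deg_tf_X\le\delta\deg X$, then $\mathfrak m(f_X)\le\varepsilon\deg X$.
\end{prop}

\begin{proof}
Remove from the target of $\partial_2$ the cone cells over the vertices of $S$, and remove from its source the $2$-cells of $S$. What remains is a square matrix $J_X(t,z)$. It is induced by a fixed matrix $J_0+tJ_1$ over the group ring of $\pi_1(M)$. The matrix $J_0$ is triangular, with diagonal entries $1$ and $1\pm\gamma$ up to units. So it is injective on $\ell^2$, and its Fuglede--Kadison determinant is $1$, see \cite[Theorem~3.14]{Luc02}.

On the removed cells, $\partial_1$ and $\partial_3$ have square blocks which reduce to the identity at $t=0$. Over the local ring of $\Q(z)[t]$ at $t=0$, the matrix $\partial_2$ is therefore equivalent to $J_X\oplus0$. Thus $J_X$ has rank $r$, and one of its $r\times r$ minors has the form $\mu=f_X\nu$, with $\nu\in\Z[z^{\pm1}][t]$ and $\nu(0,z)\ne0$.

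For $0<\eta<1$, let $\mathfrak m_\eta$ denote the mean of the logarithm of the modulus on the torus $|t|=\eta$, $|z|=1$. Jensen's formula gives $\mathfrak m_\eta(\nu)\ge\mathfrak m(\nu(0,z))\ge0$, and then
\begin{equation}\label{eq:jensen}
\mathfrak m(f_X)\le\mathfrak m_\eta(f_X)+\deg_tf_X\cdot\log\tfrac1\eta\le\mathfrak m_\eta(\mu)+\deg_tf_X\cdot\log\tfrac1\eta.
\end{equation}

Let $\sigma_j(z)$ be the singular values of $J_X(0,z)$, and let $c_X$ be the corank of $J_X$ over $\Q(t,z)$. A minor of size $r$ is bounded by the product of the $r$ largest singular values. For $|t|=\eta$, each singular value of $J_X(t,z)$ is at most $\sigma_j(z)+C\eta$, where $C\ge1$ depends only on $J_1$. On the torus, this gives
\begin{equation}\label{eq:minor}
\log|\mu(t,z)|\le\sum_j\log(\sigma_j(z)+C\eta)+c_X\log\tfrac1\eta,
\end{equation}
where the sum runs over all singular values.

By monotone convergence, the von Neumann trace of $\log(|J_0|+C\eta)$ tends to $\log1=0$ with $\eta$. Fix $\eta$ such that it is less than $\varepsilon/3$, and then $\delta$ such that $\delta\log\frac1\eta\le\varepsilon/3$. If $\mathcal F$ is large, then any prescribed finite number of moments of $J_X(0,z)^*J_X(0,z)$, divided by $\deg X$, agree with those of $J_0^*J_0$, for all $z$ of modulus $1$. So for suitable $\mathcal F$, the sum in~\eqref{eq:minor} is at most $\frac\varepsilon3\deg X$. As $J_0$ is injective, we can also ensure that $c_X\le\dim\ker J_X(0,z)\le\delta\deg X$. The conclusion follows from \eqref{eq:jensen} and~\eqref{eq:minor}.
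\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
Apply Proposition~\ref{prop:mahler} with $\varepsilon/2$, then Proposition~\ref{prop:degree}, and discard finitely many terms. This gives a residual chain whose covers $X_k$ satisfy $\mathfrak m(\Delta_{X_k})\le\frac\varepsilon2\deg X_k$.

Let $X_{k,q}$ be the regular cover of $M$ whose group is the kernel of $(\psi,\varphi):\pi_1(X_k)\to(\Z/q\Z)^2$. The complex $C_*(X_k)\otimes\Z[(\Z/q\Z)^2]$ computes the homology of a disjoint union of copies of $X_{k,q}$, of total degree $q^2\deg X_k$. By Theorem~\ref{theo:le},
\[\log|H_1(X_{k,q},\Z)_{\tors}|\le\varepsilon\deg X_{k,q}\]
for all large $q$. Choose such integers $q_k$ inductively, with $q_k$ dividing $q_{k+1}$. The groups $\Gamma_k=\pi_1(X_{k,q_k})$ form the required chain.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:cor}]
Let $Y=M\times Y'$, where $Y'$ is a point or a product of closed orientable hyperbolic surfaces. Its $\ell^2$-torsion is $-\chi(Y')\vol(M)/6\pi$, see \cite[Chapter~3]{Luc02}. Take the product of a chain given by Theorem~\ref{intro:main}, for some $\varepsilon<\vol(M)/6\pi$, with residual chains of the surface groups. The homology of the corresponding covers of $Y'$ is free, and the covers of $M$ have torsion in degree $1$ only. By the K\"unneth formula, the normalized alternating sum has absolute value at most $|\chi(Y')|\,\varepsilon$. Since $\chi(Y')\neq0$, it does not converge to the $\ell^2$-torsion.
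\end{proof}

\footnotesize
\begin{thebibliography}{AGHK26}

\bibitem[ABFG25]{ABFG}
M.~Ab\'ert, N.~Bergeron, M.~Fr\k{a}czyk, and D.~Gaboriau.
\newblock On homology torsion growth.
\newblock {\em J. Eur. Math. Soc.}, 27(6):2293--2357, 2025.

\bibitem[And70]{And}
E.~M. Andreev.
\newblock On convex polyhedra in Lobachevski\u{\i} spaces.
\newblock {\em Mat. Sb.}, 81:445--478, 1970.

\bibitem[AGHK26]{AGHK}
N.~Andrew, Y.~Guerch, S.~Hughes, and M.~Kudlinska.
\newblock Homology growth of polynomially growing mapping tori.
\newblock {\em Groups Geom. Dyn.}, 20(2):589--605, 2026.

\bibitem[AOS21]{AOS}
G.~Avramidi, B.~Okun, and K.~Schreve.
\newblock Mod $p$ and torsion homology growth in nonpositive curvature.
\newblock {\em Invent. Math.}, 226:711--723, 2021.

\bibitem[BH04]{BH}
Y.~Benoist and P.~de~la Harpe.
\newblock Adh\'erence de Zariski des groupes de Coxeter.
\newblock {\em Compos. Math.}, 140:1357--1366, 2004.

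\bibitem[B\c{S}V16]{BSV}
N.~Bergeron, M.~H. \c{S}eng\"un, and A.~Venkatesh.
\newblock Torsion homology growth and cycle complexity of arithmetic manifolds.
\newblock {\em Duke Math. J.}, 165:1629--1693, 2016.

\bibitem[BV13]{BV}
N.~Bergeron and A.~Venkatesh.
\newblock The asymptotic growth of torsion homology for arithmetic groups.
\newblock {\em J. Inst. Math. Jussieu}, 12:391--447, 2013.

\bibitem[BD15]{BD}
J.~Brock and N.~Dunfield.
\newblock Injectivity radii of hyperbolic integer homology $3$-spheres.
\newblock {\em Geom. Topol.}, 19:497--523, 2015.

\bibitem[Fri15]{Fri}
J.~Friedman.
\newblock Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture.
\newblock {\em Mem. Amer. Math. Soc.}, 233(1100), 2015.

\bibitem[GGH22]{GGH}
D.~Gaboriau, Y.~Guerch, and C.~Horbez.
\newblock On the homology growth and the $\ell^2$-Betti numbers of $\mathrm{Out}(W_n)$.
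\newblock {\em arXiv:2209.02760}, 2022.

\bibitem[Gan59]{Gan}
F.~R. Gantmacher.
\newblock {\em The theory of matrices}, volume~2.
\newblock Chelsea, New York, 1959.

\bibitem[G\'er75]{Ger}
P.~G\'erardin.
\newblock {\em Construction de s\'eries discr\`etes $p$-adiques}.
\newblock Lecture Notes in Math. 462, Springer, 1975.

\bibitem[Guo26]{Guo}
Q.~Guo.
\newblock Cofinal towers with vanishing homology torsion.
\newblock {\em arXiv:2608.06601}, 2026.

\bibitem[Kam26]{Kam}
H.~Kammeyer.
\newblock A counterexample to the determinant approximation conjecture.
\newblock {\em arXiv:2609.15567}, 2026.

\bibitem[L\^e14]{Le14}
T.~T.~Q. L\^e.
\newblock Homology torsion growth and Mahler measure.
\newblock {\em Comment. Math. Helv.}, 89:719--757, 2014.

\bibitem[L\^e18]{Le18}
T.~T.~Q. L\^e.
\newblock Growth of homology torsion in finite coverings and hyperbolic volume.
\newblock {\em Ann. Inst. Fourier}, 68:611--645, 2018.

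\bibitem[Lin93]{Lin}
P.~A. Linnell.
\newblock Division rings and group von Neumann algebras.
\newblock {\em Forum Math.}, 5:561--576, 1993.

\bibitem[LZ08]{LZ}
A.~Lubotzky and E.~Zelmanov.
\newblock Dimension expanders.
\newblock {\em J. Algebra}, 319:730--738, 2008.

\bibitem[L\"uc94]{Luc94}
W.~L\"uck.
\newblock Approximating $L^2$-invariants by their finite-dimensional analogues.
\newblock {\em Geom. Funct. Anal.}, 4:455--481, 1994.

\bibitem[L\"uc02]{Luc02}
W.~L\"uck.
\newblock {\em $L^2$-invariants: theory and applications to geometry and $K$-theory}.
\newblock Springer, Berlin, 2002.

\bibitem[L\"uc13]{Luc13}
W.~L\"uck.
\newblock Approximating $L^2$-invariants and homology growth.
\newblock {\em Geom. Funct. Anal.}, 23:622--663, 2013.

\bibitem[MVW84]{MVW}
C.~R. Matthews, L.~N. Vaserstein, and B.~Weisfeiler.
\newblock Congruence properties of Zariski-dense subgroups~I.
\newblock {\em Proc. London Math. Soc. (3)}, 48:514--532, 1984.

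\bibitem[Roh85]{Roh}
J.~Rohlfs.
\newblock On the cuspidal cohomology of the Bianchi modular groups.
\newblock {\em Math. Z.}, 188:253--269, 1985.

\bibitem[SG19]{SG}
A.~Salehi Golsefidy.
\newblock Super-approximation, II: the $p$-adic case and the case of bounded powers of square-free integers.
\newblock {\em J. Eur. Math. Soc.}, 21:2163--2232, 2019.

\bibitem[Vin71]{Vin}
\`E.~B. Vinberg.
\newblock Discrete linear groups generated by reflections.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 35:1072--1112, 1971.

\end{thebibliography}
\end{document}
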